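\documentclass[reqno,11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\pl}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\CV}{\mathcal V}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CN}{\mathcal N}
\newcommand{\CL}{\mathcal L}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CG}{\mathcal G}
\newcommand{\sd}{\mathsf d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
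\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Large data for critical nonlocal NLS]{Global well-posedness and scattering in $L^2$ below the ground state for nonlocal NLS with critical symbol growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Hamiltonian nonlocal nonlinear Schr\"odinger equations on the line whose symbol is asymptotically homogeneous of degree one. These equations are mass-critical and lose a full derivative. We prove global well-posedness in $L^2(\R)$ for all data with mass below the coercivity threshold of the energy, which is infinite in the defocusing range. For homogeneous symbols the solutions scatter and the threshold is sharp. The class contains the Calogero--Moser derivative NLS, the intermediate NLS and the quintic NLS, but most of its members have no known integrable structure, and none is used. The proof rests on two new estimates: a bilinear Strichartz estimate for rough real potentials that is uniform in the length of the time interval, and an $N$-particle Morawetz inequality that is coercive up to the ground state mass when $N$ is large.
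\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study the large-data Cauchy problem for
\begin{equation}\label{NLS}\tag{NLS}
i\pl_tu+\pl_x^2u=(a(D)|u|^2)u+\mu|u|^4u,\qquad u:\R\times\R\to\mathbb C,
\end{equation}
where $\mu\in\R$ and $D=-i\pl_x$. Our standing assumption on the symbol is
\begin{equation}\label{ass}
\boxed{a(\xi)=\alpha\xi+\beta|\xi|+b(\xi),\qquad \lim_{|\xi|\to\infty}\frac{b(\xi)}{|\xi|}=0,}
\end{equation}
where $\alpha,\beta\in\R$ and $b$ is real, even, measurable and locally bounded. For $b=0$ the equation is invariant under the $L^2$ scaling. A gauge transformation that preserves $|u|$ removes $\alpha$ and replaces $\mu$ by
\[
\gamma:=\mu+\alpha^2/4 .
\]
The gauged equation has the energy
\[
E(f)=\int_\R |f'|^2+\frac\beta2\,|f|^2\,|D|(|f|^2)+\frac\gamma3|f|^6\,dx,
\]
up to the lower order term containing $b$. Let $M_*=M_*(\beta,\gamma)\in(0,\infty]$ be the supremum of all $M$ for which there is $c_0>0$ with
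\begin{equation}\label{coer}
E(f)\ge c_0\|f'\|_2^2\qquad\text{for all $f\in H^1(\R)$ with $\|f\|_2^2\le M$.}
\end{equation}
Appendix \ref{app:B} shows that $M_*=\infty$ exactly when $\min(\beta,\gamma)\ge0$ or $\gamma>\beta^2/4$. In all other cases $M_*$ is the mass of a ground state.

For $\mu=0$, Hadama \cite{H1} proved global well-posedness in $L^2$ for real symbols of size $O(\jb\xi^{1-\delta})$, $\delta>0$. In \cite{H2} he reached the critical growth and obtained global well-posedness and scattering for small data. For large data at critical growth, conservation of mass no longer controls the lifespan. The known results concern two curves in the $(\beta,\gamma)$ plane.

The first is the line $\beta=0$. For $b=0$ this is the quintic NLS, for which Dodson \cite{D1,D2} proved global well-posedness and scattering below $M_*$. Here there is no loss of derivatives. For recent work on other mass-critical equations without such a loss, see \cite{MMRZ,W}.

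The second is the parabola $\gamma=\beta^2/4$. It contains the integrable Calogero--Moser derivative NLS (CM-DNLS), $a(\xi)=\pm(\xi+|\xi|)$, and the intermediate NLS (INLS), $a(\xi)=\beta\xi(1+\coth h\xi)+c$. For CM-DNLS on the Hardy space $L^2_+$, integrability gives global well-posedness below the soliton mass \cite{GL,KLV} and scattering in the defocusing case \cite{Ch}. Scattering for weighted data is studied in \cite{KK,KLMV}. Outside the Hardy space, Chapouto, Forlano and Laurens \cite{CFL} proved local well-posedness in $H^s$, $s>0$, and global well-posedness for the integrable models when the mass is small.

We know of no earlier large-data global result in $L^2$ off these two curves, even for the defocusing model $i\pl_tu+\pl_x^2u=(|D||u|^2)u$. Our main result covers the whole plane. Recall that a bounded set $\Omega\subset L^2$ is \emph{equicontinuous} if $\sup_{\phi\in\Omega}\int_{|\xi|>K}|\widehat\phi|^2\to0$ as $K\to\infty$.

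\begin{theorem}\label{main}
Assume \eqref{ass}.
\begin{itemize}
\item[$(i)$] For every $\phi\in L^2(\R)$ with $\|\phi\|_2^2<M_*$, \eqref{NLS} has a unique global solution $u\in C(\R;L^2_x)$ with $u(0)=\phi$ and $|u|^2\in L^2_{t,\rm loc}H^{1/2}_x$, in the sense of Definition \ref{def:sol}. Its mass is constant. For each $T>0$ the map $\phi\mapsto(u,|u|^2)\in C([-T,T];L^2)\times L^2([-T,T];H^{1/2})$ is locally Lipschitz.
\item[$(ii)$] If $\Omega$ is equicontinuous and $\sup_\Omega\|\phi\|_2^2<M_*$, then $\{u(t):u(0)\in\Omega,\ |t|<T\}$ is equicontinuous for every $T<\infty$. If $b=0$, one may take $T=\infty$.
\item[$(iii)$] If $b=0$, the solutions in $(i)$ satisfy $u\in L^6(\R^2)$ and $|u|^2\in L^2(\R;\dot H^{1/2})$, and there are $\phi_\pm\in L^2$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\pl_x^2}\phi_\pm\|_2=0 .
\]
\item[$(iv)$] If $b=0$ and $M_*<\infty$, then at mass $M_*$ there are a standing wave and a solution that blows up in finite time.
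\end{itemize}
\end{theorem}

For the purely cubic equation of \cite{H1,H2}, this classifies all real scale-invariant symbols.

\begin{corollary}\label{cor}
Let $\mu=0$ and $a(\xi)=a_\pm|\xi|$ for $\pm\xi>0$, where $(a_+,a_-)\in\R^2\setminus\{0\}$. Every $L^2$ datum generates a global scattering solution if and only if $\max(a_+,a_-)>0$.
\end{corollary}

\begin{remark}
For CM-DNLS and INLS we have $M_*=\infty$ if $\beta>0$ and $M_*=2\pi/|\beta|$ if $\beta<0$. Thus $(ii)$ includes the large-data equicontinuity conjectured in \cite{CFL} for the defocusing integrable models.
\end{remark}

\begin{remark}
Unlike \cite{D1,D2}, we do not bound the space-time norms in $(iii)$ in terms of the mass alone. We also require the odd part of $a$ to be linear, because the proof uses the energy.
\end{remark}

\subsection{Notation}
\begin{itemize}
\item The Fourier transform is unitary, and $\jb{f,g}=\int f\bar g$. The Hilbert transform $\CH$ has kernel $1/(\pi(x-y))$, so $|D|=\CH\pl_x$.
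\item $S(t)=e^{it\pl_x^2}$, and $S_V(t,s)$ is the propagator of $i\pl_tu+\pl_x^2u=Vu$. We write $S_V\phi$ for the function $t\mapsto S_V(t,0)\phi$, and $S\phi=S_0\phi$.
\item $\tau_hf=f(\cdot-h)$, $\delta_h=\tau_h-1$ and $\Delta_h=\delta_h+\delta_{-h}$.
\item Fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put
\[
P=\chi(D),\qquad \Pi=1-P,\qquad \psi(k)=\sgn(k)(1-\chi(k)),\qquad A=|D|\Pi=D\psi(D).
\]
\item $\CN(\varrho)=\beta|D|\varrho+\gamma\varrho^2$ and $\fh(\phi)=\|\pl_x\phi\|_{H^{-1}}$. Thus $\|\pl_xP\phi\|_2+\|\Pi\phi\|_2\ls\fh(\phi)$.
\item On a time interval, densities are measured by
\[
\|\sigma\|_{\dot Y}=\|\pl_x\sigma\|_{L^2_tH^{-1/2}_x},\qquad \|\sigma\|_Y=\|\sigma\|_{\dot Y}+\|\sigma\|_{L^\infty_tL^1_x}.
\]
With $\mathcal W=L^{3/2}_{t,x}\cap L^2_tL^1_x$, potentials are measured in the Banach spaces
\[
\CV=L^2_tH^{-1/2}_x+\mathcal W,\qquad \CZ=\pl_x(L^2_tH^{1/2}_x)+\Pi\mathcal W,
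\]
normed by the infimum over decompositions. We have $\CZ\subset\CV\subset L^2_tH_x^{-3/4}$ and
\begin{equation}\label{VZ}
\|PV\|_{L^2_{t,x}}+\|\Pi V\|_\CZ+\|\pl_xPV\|_\CZ+\|\pl_x^2PV\|_\CZ+\jb h^{-1}\|\delta_hV\|_\CZ\ls\|V\|_\CV ,
\end{equation}
uniformly in the interval. Product estimates for these spaces are in Appendix \ref{app:A}.
\end{itemize}

\subsection{Novelty and idea of the proof}
\subsubsection{Novelty}
There are two main new estimates.
\begin{itemize}
\item Proposition \ref{key} gives $\|S_V\phi\cdot\ov{S_{V'}\phi'}\|_Y\ls\|\phi\|_2\|\phi'\|_2$ on intervals of any length, when $V,V'$ are real and small in $\CV$. At low frequency such potentials are only in $L^2_{t,x}$, so $S_V$ need not stay close to the free flow.
\item Proposition \ref{mor} is an interaction Morawetz inequality with a bounded weight, valid for every mass below $M_*$. The weight comes from the distance to the diagonal in $\R^N$. As $N\to\infty$, a Hardy inequality outweighs the localization errors.
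\end{itemize}

Interaction Morawetz estimates go back to \cite{CKSTT}. In the defocusing one-dimensional case, the weight with $N=2$ is in \cite{CGT,PV} and the weight with $N=4$ is in \cite{CHVZ}. For focusing problems, weights with a time-dependent radius are used in \cite{D2,SZ}. Ifrim and Tataru \cite{IT} used Morawetz identities to propagate bilinear estimates globally for small solutions. Proposition \ref{key} plays the role of Dodson's long-time Strichartz estimates. Like Wang's proof \cite{W} for the defocusing cubic NLS on $\R^2$, our argument avoids concentration compactness.

\subsubsection{Idea of the proof}
We adopt the density formulation of \cite{H1}. For $\alpha=0$ and $b=0$ it reads
\begin{equation}\label{dens}
V=\CN(\varrho),\qquad \varrho=|S_V\phi|^2 .
\end{equation}
After rescaling, $\fh(\phi)\le\ep$. Suppose that $\|\varrho\|_{\dot Y}$ is below a fixed small constant on $[0,T]$. The linearization of \eqref{dens} is not a small perturbation of the identity, because the mass is large. Nevertheless it is invertible uniformly in $T$ (Section \ref{sec:lin}). Applying the inverse to differences of translates gives $\|\Delta_hV\|_\CZ\ls h^2+\ep$. Hence $u$ is close to a smooth function that solves \eqref{NLS} up to a small real potential. The energy and the Morawetz inequality apply to this function and give $\|\varrho\|_{\dot Y}+\sup_t\fh(u(t))\ls\ep^{1/16}$. This closes the bootstrap and yields global existence. Scattering follows from the pseudoconformal symmetry, as in \cite{BC,T}.

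\section{Construction of $S_V$}\label{sec:SV}
For $V\in L^2_t\dot H^{-1/2}_x$ the results of this section are due to Hadama \cite{H2}. We need to allow an $L^{3/2}_{t,x}$ part as well, and we give a short complete proof. As in \cite{H2}, one estimates two terms of the Dyson series and then argues by induction; our proof for the second term is different.

We call a potential \emph{regular} if its spatial Fourier transform is supported in a fixed compact set. Regular potentials are dense in $\CV$ and $\CZ$ and lie in $L^2_tH^s_x$ for every $s$. For them $S_V$ is classical and preserves each $H^s$. We use the Strichartz estimates in $L^6_{t,x}$ and $L^4_tL^\infty_x$, and the Ozawa--Tsutsumi estimate \cite{OT}
\begin{equation}\label{OT}
\|Sf\cdot\ov{Sg}\|_{L^2(\R;\dot H^{1/2})}\ls\|f\|_2\|g\|_2 .
\end{equation}

\subsection{The first two terms of the Dyson series}
Write $V^\sharp(t)=S(-t)V(t)S(t)$ and $\mathcal P=L^2_t\dot H^{-1/2}_x+L^{3/2}_{t,x}+L^1_tL^\infty_x$.

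\begin{lemma}\label{two}
In the operator norm of $L^2$,
\[
\Big\|\int V^\sharp(t)\,dt\Big\|\ls\|V\|_{\mathcal P},\qquad
\Big\|\iint_{s<t}V'^\sharp(t)V^\sharp(s)\,ds\,dt\Big\|\ls\|V'\|_{\mathcal P}\|V\|_{\mathcal P}.
\]
\end{lemma}

\begin{proof}
The first bound is dual to \eqref{OT} and the Strichartz estimate. If both potentials are in $L^{3/2}_{t,x}+L^1_tL^\infty_x$, the second follows from the inhomogeneous Strichartz estimate. Taking adjoints and reversing time if necessary, we may therefore assume $\|V\|_{L^2\dot H^{-1/2}}=1$. Let $u=Sf$ and $v=Sg$ with $\|f\|_2=\|g\|_2=1$, and let $w(t)=\int_{-\infty}^tS(t-s)V(s)u(s)ds$. It suffices to prove
\begin{equation}\label{wgoal}
\|w\|_{L^\infty_tL^2_x\cap L^6_{t,x}}+\|w\bar v\|_{L^2_t\dot H^{1/2}_x}\ls1 .
\end{equation}
By linearity, reflection and density, assume $\widehat V\in C_c^\infty(\R\times(0,\infty))$. We have
\[
S(\theta)e^{ikx}S(-\theta)f=e^{ikx-i\theta k^2}f(x-2\theta k).
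\]
Substituting $y=x-2(t-s)k$, we see that $\Gamma(t)=\int_\R S(t-s)V(s)S(s-t)ds$ has the kernel
\[
\Gamma(t,x,y)=\frac1{\sqrt{2\pi}}\int_0^\infty\widehat V\Big(t-\frac{x-y}{2k},k\Big)e^{ik(x+y)/2}\frac{dk}{2k},
\]
whose $L^2_{x,y}$ norm is $2^{-1/2}$. Under this substitution $s<t$ becomes $y<x$, so
\[
w(t,x)=\int_{-\infty}^x\Gamma(t,x,y)u(t,y)\,dy .
\]
Since $\Gamma(t)=S(t)\Gamma(0)S(-t)$, we can write $\Gamma(t,x,y)=\sum_ns_n(Sp_n)(t,x)\ov{(Sq_n)(t,y)}$ with orthonormal systems $(p_n),(q_n)$ and $\sum s_n^2\le1$. Then $|w|^2\le\sum s_n^2|Sp_n|^2$, which bounds the first norm in \eqref{wgoal}.

Put $G(x,y)=\bar v(x)\Gamma(x,y)$. At a fixed time,
\[
(w\bar v)(x)-(w\bar v)(x')=\int_{-\infty}^{x'}\big(G(x,y)-G(x',y)\big)u(y)\,dy+\int_{x'}^xG(x,y)u(y)\,dy .
\]
Square this and integrate against $|x-x'|^{-2}dx\,dx'$. Use Cauchy--Schwarz in $y$ for the first term and Hardy's inequality in $x'$ for the second. This gives
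\[
\|w\bar v\|_{\dot H^{1/2}}^2\ls\sum_ns_n^2\|\bar v\,Sp_n\|^2_{\dot H^{1/2}}+\iint|G(x,y)u(y)|^2dx\,dy .
\]
The last integral is at most $\|u\|_\infty^2\|v\|_\infty^2$. Integration in time proves \eqref{wgoal}.
\end{proof}

\subsection{Short-time construction}
\begin{proposition}\label{short}
There is $\eta_0>0$ with the following property. If $I=[t_0,t_1]$ has length at most $1$ and $V,V'$ are regular with $\CV(I)$ norms at most $\eta_0$, then $\|S_V(t,s)\|\le2$ for $t,s\in I$, and
\[
\|S_V(t,t_0)\phi\cdot\ov{S_{V'}(t,t_0)\phi'}\|_{L^2(I;H^{1/2})}\ls\|\phi\|_2\|\phi'\|_2 .
\]
\end{proposition}

\begin{proof}
We use the bisection argument of rough path theory \cite{L,Da}. Write $V=V_1+V_2+V_3$ with regular pieces of size $O(\eta_0)$ in the three summands of $\mathcal P$. For $J=[s,t]\subset I$ put
\[
\omega(J)=\|V_1\|^2_{L^2(J;\dot H^{-1/2})}+\|V_2\|^{3/2}_{L^{3/2}(J\times\R)}+\|V_3\|_{L^1(J;L^\infty)}+\theta\|V\|_{L^1(J;L^\infty)},
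\]
with $\theta>0$ so small that $\omega(I)\ls\eta_0$. This function is additive and continuous. Expand
\[
U(J):=S(-t)S_V(t,s)S(s)=1+W_1(J)+W_2(J)+R(J),
\]
where $W_n$ is the $n$-th Dyson term. Lemma \ref{two} gives $\|W_n(J)\|\ls\omega(J)^{n/2}$ for $n=1,2$.

We claim that $\|R(J)\|\le C_1\omega(J)^{3/2}$ for an absolute constant $C_1$. This holds if $\omega(J)$ is small enough, since then $\|R(J)\|\ls(\omega(J)/\theta)^3$. Suppose that it holds whenever $\omega\le\omega_0$, and let $\omega=\omega(J)\le2\omega_0$. Split $J$ into consecutive intervals $J_1,J_2$ with $\omega(J_i)=\omega/2$. In the identity $U(J)=U(J_2)U(J_1)$ the terms of degree at most two in $V$ cancel. Hence
\[
\|R(J)\|\le\big(2^{-1/2}C_1+C(1+C_1\omega^{1/2})^2\big)\omega^{3/2}\le C_1\omega^{3/2}
\]
if $C_1=16C$ and $\eta_0$ is small. The claim follows. Thus $\|U(J)-1\|\le1/2$, which proves the first assertion.

The argument also applies to matrix potentials. Apply it to $\big(\begin{smallmatrix}\ov{V'}&Z\\0&V\end{smallmatrix}\big)$, where $Z$ is regular and $\|Z\|_{L^2H^{-1/2}}\le\eta_0$. The upper right entry of the propagator is
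\[
-iS_{\ov{V'}}(t_1,t_0)\int_IS_{V'}(t,t_0)^*Z(t)S_V(t,t_0)\,dt .
\]
So the integral has norm $O(1)$, and the bilinear estimate follows by duality.
\end{proof}

\subsection{Extension to general potentials}\label{sec:ext}
The quantities in Proposition \ref{short} are holomorphic in $V$ and $\ov{V'}$. By Cauchy's estimates they are Lipschitz on the ball of radius $\eta_0/2$, and they extend by density to all potentials in this ball. In particular, if $\|V\|_\CV,\|V'\|_\CV\le\nu\le\eta_0/2$ on $[0,1]$, then
\begin{gather}
\Big\|S_V(1,0)-S(1)+i\int_0^1S(1-s)V(s)S(s)\,ds\Big\|\ls\nu^2,\label{taylor}\\
\|S_V\phi\cdot\ov{S_{V'}\phi'}-S\phi\cdot\ov{S\phi'}\|_{Y([0,1])}\ls\nu\|\phi\|_2\|\phi'\|_2 .\label{lip}
\end{gather}

For a general $V\in\CV(I)$ with $I$ compact, we define $S_V$ by composing over short subintervals. The group law, strong continuity, and unitarity for real $V$ pass to the limit from regular potentials. The map $(V,\phi)\mapsto(S_V\phi,|S_V\phi|^2)\in C_tL^2_x\times L^2_tH^{1/2}_x$ is continuous, and its first component is holomorphic. If in addition $V\in L^1_tL^\infty_x$, then $S_V$ is the classical propagator, as one sees by mollifying $V$ and using dominated convergence in Duhamel's formula.

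\section{Bilinear Strichartz estimates for $S_V$ on long intervals}
\subsection{An interaction functional}
For $f,g\in L^2$ consider the ambiguity function
\[
F_{f,g}(r,k)=\frac1{\sqrt{2\pi}}\int e^{-ikx}f(x+r/2)\ov{g(x-r/2)}\,dx .
\]
It is the image of $f(x)\ov{g(y)}$ under a unitary map of $L^2(\R^2)$ that turns $x-y$ into $r$ and $D_x+D_y$ into $k$. Moreover,
\begin{equation}\label{shear}
F_{S(t)f,S(t)g}(r,k)=F_{f,g}(r-2tk,k),\qquad|F_{g,f}(r,k)|=|F_{f,g}(-r,-k)|.
\end{equation}
Put $\Lambda=(1+r^2+k^2)^{1/2}$ and
\[
q(r,k)=\frac k{\jb k}\arctan\frac r{\jb k},\qquad\CQ(f,g)=\iint q\,|F_{f,g}|^2,\qquad\sd(f,g)=\|k\Lambda^{-1}F_{f,g}\|_{L^2(\R^2)}.
\]
Both $\CQ$ and $\sd$ are symmetric. For a finite set $\mathcal F$, let $\sd(\mathcal F)=\max_{f,g\in\mathcal F}\sd(f,g)$. The function $q$ and its derivatives are bounded, and $\pl_rq=k/\Lambda^2$. Since $\Lambda(r+2tk,k)\sim\Lambda(r,k)$ for $|t|\le1$, \eqref{shear} gives
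\begin{equation}\label{mono}
\sd(S(t)f,S(t)g)\sim\sd(f,g)\quad(|t|\le1),\qquad\CQ(S(1)f,S(1)g)-\CQ(f,g)\sim\sd(f,g)^2 .
\end{equation}

\begin{lemma}\label{solid}
For $f,g\in L^2$,
\begin{gather}
\int_{|k|\le2}k^2|\widehat{f\bar g}(k)|^2dk+\|Sf\cdot\ov{Sg}\|^2_{\dot Y([-1,1])}\ls\sd(\{f,g\})^2,\label{solid1}\\
\|\jb r^{-1}F_{f,g}\|_2\ls\|f\|_2\|g\|_2^{1/3}\sd(g,g)^{1/3}.\label{solid2}
\end{gather}
\end{lemma}

\begin{proof}
Let $G(r)=\int k^2\chi(k/2)|F_{f,g}(r,k)|^2dk\ge0$. The first term in \eqref{solid1} is at most $G(0)=PG(0)+\Pi G(0)$, and
\[
|PG(0)|\ls\int\jb r^{-2}G(r)\,dr\ls\sd(f,g)^2 .
\]
Next expand the square in $G$, group the two factors of $f$ and the two factors of $g$, and use Plancherel's theorem. With a Schwartz function $\kappa$, this gives
\[
G(r)=\iint\kappa(h)e^{ir\xi}F_{f,f}(h,\xi)\ov{F_{g,g}(h,\xi)}\,dh\,d\xi .
\]
For $|\xi|\ge1$ we have $|\kappa(h)|\ls\xi^2/\Lambda(h,\xi)^2$. Hence $|\Pi G(0)|\ls\sd(f,f)\sd(g,g)$, and the first term is bounded. By \eqref{mono}, so is the contribution of $|k|\le2$ to the second term. The rest is at most
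\[
\int_{-1}^1\int_{|k|\ge2}|k||F_{f,g}(-2tk,k)|^2dk\,dt=\frac12\int_{|k|\ge2}\int_{|r|\le2|k|}|F_{f,g}|^2\,dr\,dk\ls\sd(f,g)^2 .
\]

For \eqref{solid2}, choose $\varphi\in L^1$ with $\varphi\ge1_{[-1,1]}$ and $\operatorname{supp}\widehat\varphi\subset[-1,1]$. Then
\[
\|\jb r^{-1}F_{f,g}\|_2^2=\iint\frac{|f(x)|^2|g(y)|^2}{\jb{x-y}^2}\ls\|f\|_2^2\,\|\varphi*|g|^2\|_\infty\ls\|f\|_2^2\,\|P|g|^2\|_\infty .
\]
Now use \eqref{solid1} and the inequality $\|\sigma\|_\infty^3\ls\|\sigma\|_1\|\sigma'\|_2^2$.
\end{proof}

For a bounded function $p(r,k)$ and $g\in L^2$, define the operator $m_p=m_p^g$ by
\[
\jb{m^g_pf,f'}=\iint p\,F_{f,g}\ov{F_{f',g}} .
\]
Then $\|m^g_pf\|_2\le\|g\|_2\|pF_{f,g}\|_2$, and $m_p$ is self-adjoint for real $p$. Directly from the definition,
\begin{equation}\label{cov}
\tau_{-z}m_p\tau_z=m_{p(\cdot+z,\cdot)},\qquad e^{-izx}m_pe^{izx}=m_{p(\cdot,\cdot+z)} .
\end{equation}
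Thus $i[D,m_p]=m_{\pl_rp}$ and $-i[x,m_p]=m_{\pl_kp}$.

\begin{lemma}\label{mult}
Let $\mathcal F$ be a finite subset of the unit ball of $L^2$, and let $f,g\in\mathcal F$. Suppose that $p\in C^1$ satisfies
\[
|p|+|\pl_kp|\ls1,\qquad|\pl_rp|\ls|k|\Lambda^{-1}+\jb r^{-2}.
\]
Then $\sd(\mathcal F\cup\{m_p^gf\})\ls\sd(\mathcal F)$.
\end{lemma}

\begin{proof}
Write $m=m^g_p$ and $\sd=\sd(\mathcal F)\le1$. Split $\pl_rp=p_1+p_2$ with $|p_1|\ls|k|/\Lambda$ and $|p_2|\ls\jb r^{-2}$. Then $\|m_{p_1}f\|_2\ls\sd$. Cauchy--Schwarz and \eqref{solid2} give $\|m_{p_2}\|\ls\sd^{2/3}$. So $e=[D,m]f$ satisfies $\|e\|_2\ls\sd^{2/3}$.

The operators $m$, $[x,m]$ and $[D,m]$ are bounded. Hence $m^*\otimes1$ is bounded for the norm $\|\Lambda F\|_2$, and by duality $m\otimes1$ is bounded for the norm $\|\Lambda^{-1}F\|_2$. For $h\in L^2$ we have
\[
(D_x+D_y)(mf\otimes\bar h)=(m\otimes1)(D_x+D_y)(f\otimes\bar h)+e\otimes\bar h .
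\]
If $\|h\|_2\ls1$, this identity and \eqref{solid2} imply
\[
\sd(mf,h)\ls\sd(f,h)+\sd^{2/3}\,\sd(h,h)^{1/3}.
\]
Taking $h\in\mathcal F$ gives $\sd(mf,h)\ls\sd$. Then taking $h=mf$ gives $\sd(mf,mf)\ls\sd$.
\end{proof}

\subsection{The key estimate}
Let $\eta_1>0$ be a small absolute constant. We call $V$ \emph{admissible} on $[0,T]$ if $V=V^0+Z$, where $V^0$ is real, $Z$ may be complex, and $\|V^0\|_\CV+\|Z\|_\CZ\le\eta_1$.

\begin{proposition}[Key estimate]\label{key}
If $V,V'$ are admissible on $[0,T]$, then, with constants independent of $T$,
\[
\|S_V\phi\|_{L^\infty_tL^2_x}\ls\|\phi\|_2,\qquad\|S_V\phi\cdot\ov{S_{V'}\phi'}\|_Y\ls\|\phi\|_2\|\phi'\|_2 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: Reductions.}
We may assume that the potentials are regular. Extending them by zero, we may assume that $T$ is an integer. By \eqref{VZ} we can move $\Pi V^0$ into $Z$. Then $V^0$ has frequencies in $[-2,2]$ and $\|V^0\|_{L^2_{t,x}}+\|Z\|_\CZ\ls\eta_1$. We do the same for $V'$.

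Let $u=S_V\phi$ and $u'=S_{V'}\phi'$. By homogeneity, assume that $\|\phi\|_2=\|\phi'\|_2$ and $\sup_t\max(\|u\|_2,\|u'\|_2)=1$. It suffices to prove
\begin{equation}\label{goal}
\|f\bar g\|_{\dot Y}\ls1\qquad\text{for }f,g\in\{u,u'\}.
\end{equation}
Indeed, the identity $\pl_t\|u\|_2^2=2\int\Im Z\,|u|^2$, its analogue for $u'$, and Lemma \ref{prod}$(i)$ then give $1\le\|\phi\|_2^2+C\eta_1$. So $\|\phi\|_2\ge1/2$, and both assertions follow.

\textbf{Step 2: One unit of time.}
Let $\nu_n$ be the larger of the $\CV([n,n+1])$ norms of $V$ and $V'$, so that $\sum\nu_n^2\ls\eta_1^2$. Put $\sd_n=\sd(\{u(n),u'(n)\})$ and $\mathsf D^2=\sum_{0\le n<T}\sd_n^2$. For $f,g\in\{u,u'\}$ and $s\in[n,n+1)$ define
\[
f_*(s)=S(s-n)f(n),\qquad\tilde f(s)=S(s-n-1)\,m_q^{S(1)g(n)}S(1)f(n),\qquad\sigma_{f,g}=f_*\ov{\tilde f}.
\]
Let $V_f$ be the potential belonging to $f$. Since $\CQ$ is a bounded quartic form, \eqref{taylor} and \eqref{mono} give
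\begin{equation}\label{incr}
\begin{aligned}
&\CQ(f(n+1),g(n+1))-\CQ(f(n),g(n))\\
&\qquad\ge c\,\sd(f(n),g(n))^2+2\Im\int_n^{n+1}\!\!\int(V_f\sigma_{f,g}+V_g\sigma_{g,f})\,dx\,ds-C\nu_n^2 .
\end{aligned}
\end{equation}
The symbol $q$ satisfies the hypotheses of Lemma \ref{mult}. By that lemma, \eqref{mono} and \eqref{solid1}, we have $\|\sigma_{f,g}\|_{\dot Y([n,n+1])}\ls\sd_n$. Hence $\|\sigma_{f,g}\|_{Y([0,T])}\ls1+\mathsf D$. By Lemma \ref{prod}$(i)$, the $Z$ parts contribute $O(\eta_1(1+\mathsf D))$ to the sum of \eqref{incr} over $n$.

\textbf{Step 3: The real part at low frequency.}
Only $\Im\sigma_{f,g}$ is paired with $V^0$. We claim that
\begin{equation}\label{imag}
\int_{|\xi|\le2}|\widehat{\Im\sigma_{f,g}}(s,\xi)|^2d\xi\ls\sd_n^2\qquad(n\le s<n+1).
\end{equation}
Fix $s$ and put $q_s(r,k)=q(r+2(n+1-s)k,k)$. By \eqref{shear}, $\tilde f=mf_*$ with $m=m^{g_*}_{q_s}$. Define
\[
H(\xi,z)=\jb{e^{-i\xi x}m^{g_*}_{q_s(\cdot,\cdot-z)}f_*,f_*}.
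\]
Self-adjointness and \eqref{cov} give
\[
2i\sqrt{2\pi}\,\widehat{\Im\sigma_{f,g}}(\xi)=\jb{(me^{-i\xi x}-e^{-i\xi x}m)f_*,f_*}=H(\xi,\xi)-H(\xi,0).
\]
By the mean value theorem and the Sobolev inequality in $z$, the left side of \eqref{imag} is therefore bounded by a constant times
\[
\sum_{j=1,2}\int_{-2}^2\int_{-2}^2\xi^2|\pl_z^jH(\xi,z)|^2\,d\xi\,dz .
\]
Up to a constant, $\pl_z^jH(\cdot,z)$ is the Fourier transform of $\ov{f_*}\,m_p^{g_*}f_*$, where $p=(\pl_k^jq_s)(\cdot,\cdot-z)$. The first and second derivatives of $\pl_rq=k/\Lambda^2$ are $O(\Lambda^{-2})$. So these symbols satisfy $|p|+|\pl_kp|\ls1$ and $|\pl_rp|\ls\jb r^{-2}$. Lemma \ref{mult} and \eqref{solid1} now prove \eqref{imag}. Consequently the $V^0$ parts contribute $O(\eta_1\mathsf D)$.

\textbf{Step 4: Conclusion.}
Sum \eqref{incr} over $n$ and over the pairs $(f,g)$. Since $\CQ$ is bounded, we get $\mathsf D^2\ls1+\eta_1(1+\mathsf D)$, so $\mathsf D\ls1$. By \eqref{lip} and \eqref{solid1}, $\|f\bar g\|_{\dot Y}^2\ls\sum_n(\sd_n^2+\nu_n^2)\ls1$. This is \eqref{goal}.
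\end{proof}

\subsection{Basic consequences}
Let $\mathbb B$ be the closed convex hull in $C([0,T];L^2)$ of all $S_V\phi$ with $V$ admissible and $\|\phi\|_2\le1$. Let $\|\cdot\|_X$ be the norm with unit ball $\mathbb B$. It is invariant under spatial translations. Proposition \ref{key} and lower semicontinuity give
\begin{equation}\label{X}
\|f\|_{L^\infty_tL^2_x}\ls\|f\|_X,\qquad\|f\bar g\|_Y\ls\|f\|_X\|g\|_X .
\end{equation}
Let $V$ be real with $\|V\|_\CV\le\eta_1/2$. Expand $S_{V+Z}\phi=\sum_{n\ge0}S_V^{(n)}[Z]\phi$ in homogeneous terms in $Z$. Cauchy's formula writes each term as an average of admissible solutions, so
\begin{equation}\label{cauchy}
\|S_V^{(n)}[Z]\phi\|_X\le(2\|Z\|_\CZ/\eta_1)^n\|\phi\|_2 .
\end{equation}
For regular potentials, $w=S_V^{(1)}[Z]\phi$ solves $(i\pl_t+\pl_x^2-V)w=ZS_V\phi$ with $w(0)=0$. Differentiating the equation of $v=S_V\phi$ gives, for regular $V$ and $\phi\in H^2$,
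\begin{equation}\label{deriv}
\begin{aligned}
v_x&=S_V\phi_x+S_V^{(1)}[V_x]\phi,\\
v_{xx}&=S_V\phi_{xx}+2S_V^{(1)}[V_x]\phi_x+S_V^{(1)}[V_{xx}]\phi+2S_V^{(2)}[V_x]\phi .
\end{aligned}
\end{equation}

\section{The linearized density equation}\label{sec:lin}
From now on, constants may depend on $\beta,\gamma$ and a mass bound $M$, but not on the time interval. For real $V$ with $\|V\|_\CV\le\eta_1/2$ and real $Z\in\CZ$, put
\[
\sigma[Z]=2\Re\big(\ov{S_V\phi}\cdot S_V^{(1)}[Z]\phi\big),\qquad\CL Z=\CL_{V,\phi}Z=A\sigma[Z].
\]
By \eqref{X} and \eqref{cauchy}, $\CL$ is bounded on the real subspace $\CZ_\R$.

\begin{proposition}\label{inv}
For each $M>0$ there is $\eta_2>0$ such that, if $\|\phi\|_2^2\le M$ and $\|V\|_{\CV([0,T])}+\fh(\phi)\le\eta_2$, then $1-\beta\CL$ is invertible on $\CZ_\R([0,T])$ and $\|(1-\beta\CL)^{-1}\|\ls1$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Reductions.}
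We prove that $\|Z\|_\CZ\ls\|(1-\beta\CL)Z\|_\CZ$, uniformly for $\beta$ in bounded sets. Invertibility then follows by the method of continuity in $\beta$. Write $\eta=\eta_2$. Cauchy's formula for $S_{PV+z_1\Pi V+z_2Z}$ shows that $\|\CL_{V,\phi}-\CL_{PV,P\phi}\|\ls\eta$. So we may replace $(V,\phi)$ by $(PV,P\phi)$. We may also assume that $Z$ is regular and $\|Z\|_\CZ=1$.

Put $v=S_V\phi$, $w=S_V^{(1)}[Z]\phi$, $\zeta=\bar vw$, $\sigma=2\Re\zeta$ and $R=Z-\beta A\sigma$. All these functions are smooth in $x$. By \eqref{VZ}, \eqref{cauchy} and \eqref{deriv},
\begin{equation}\label{vw}
\|v\|_X+\|w\|_X\ls1,\qquad\|v_x\|_X+\|v\|_{L^\infty_{t,x}}^2\ls\eta,\qquad\|\delta_hv\|_X+\|\delta_hV\|_\CZ\ls\eta|h|.
\end{equation}

\textbf{Step 2: The mass of $w$.}
Since $V$ and $Z$ are real,
\[
\pl_t\|w\|_2^2=-2\int Z\Im\zeta\,dx,\qquad D^2\Im\zeta=\tfrac12\sigma_t-2\pl_x\Im(\bar v_xw).
\]
Apply $\Pi|D|^{-1}$ to the second identity and pair with $\sigma$. This gives
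\[
\Big|\int_0^t\!\!\int\sigma\,A\Im\zeta\Big|\ls\|\sigma(t)\|_2^2+\|\sigma\|_{\dot Y}\|\bar v_xw\|_{\dot Y}\ls\eta .
\]
Inserting $Z=\beta A\sigma+R$ in the first identity and using Lemma \ref{prod}$(i)$, we obtain
\begin{equation}\label{massw}
\sup_t\|w(t)\|_2^2\ls\|R\|_\CZ+\eta .
\end{equation}

\textbf{Step 3: The interaction of $w$ with $v$.}
Let $J(t)=\iint\sgn(r)\psi(k)|F_{w,v}|^2$, so that $|J|\ls\|w\|_2^2$. We can write $i\psi(D)=\mathrm{p.v.}\int\kappa(h)\tau_h\,dh$, where $\kappa$ is real and odd and $h\kappa(h)$ is a Schwartz function. With $\theta_h=\bar w\,\tau_hw$ and $\nu_h=v\,\tau_h\bar v$,
\[
J=-i\,\mathrm{p.v.}\!\int\kappa(h)\int\theta_h\,(\sgn*\nu_h)\,dx\,dh .
\]
By \eqref{shear}, the free evolution contributes $4\jb{A\zeta,\zeta}$ to $J'$. The potential $V$ contributes
\[
-\int\kappa(h)\int\delta_hV\,\big(\theta_h\,(\sgn*\nu_h)+\nu_h\,(\sgn*\theta_h)\big)\,dx\,dh .
\]
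Its time integral is $O(\eta)$ by \eqref{X}, \eqref{vw} and Lemma \ref{prod}$(iii)$. The source $Zv$ contributes
\[
2\Re\,\mathrm{p.v.}\!\int\kappa(h)\int Z\,\bar v\,\tau_hw\,(\sgn*\nu_h)\,dx\,dh .
\]
Here $\bar v\,\tau_hw-\tau_h\zeta=-\ov{\delta_hv}\,\tau_hw$ and $\nu_h-\nu_0=v\,\ov{\delta_hv}$ have $Y$ norm $O(\eta|h|)$. By the same lemma, the time integral of this contribution equals
\[
\iint Z\,\Theta\,y\,dx\,dt+O(\eta),\qquad\Theta=\sgn*|v|^2,\quad y=i\psi(D)\sigma .
\]
The part $R$ of $Z$ gives $O(\|R\|_\CZ)$, again by Lemma \ref{prod}$(iii)$. The function $y$ is real and $A\sigma=-y_x$. So the other part gives
\[
-\beta\iint\Theta\,yy_x=\beta\iint|v|^2y^2=O\big(\eta\|\sigma\|_{\dot Y}^2\big)=O(\eta).
\]

Integrating $J'$ and using \eqref{massw}, we conclude that
\[
\|A\sigma\|_\CZ^2\ls\int_0^T\jb{A\zeta,\zeta}\,dt\ls\|R\|_\CZ+\eta .
\]
Therefore $1=\|Z\|_\CZ\ls\|R\|_\CZ+(\|R\|_\CZ+\eta)^{1/2}$. For small $\eta$ this forces $\|R\|_\CZ\gtrsim1$.
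\end{proof}

\section{A Morawetz estimate below the threshold}
Fix $M<M_*$. For a bounded weight $\Theta$, a real function $f\in H^1$ and $n=f^2$, put
\[
\CI(\Theta,f)=\int\Theta'(4f_x^2-n_{xx})+2(\Theta n)_x\,\CN(n)\,dx .
\]
Integration by parts gives
\begin{equation}\label{I}
\CI(\Theta,f)=\int\Theta'\,(4e(f)-n_{xx})+\beta\,n_x[\Theta,\CH]n_x\,dx,\qquad e(f)=f_x^2+\frac\beta2n|D|n+\frac\gamma3n^3 .
\end{equation}
We begin with one fixed weight. The averaged cutoff in the proof is in the spirit of \cite{D2,DM}.

\begin{lemma}\label{one}
Let $\Theta_*(x)=x/\jb x$ and $w=\Theta_*'=\jb x^{-3}$. There are $c_1,C_1>0$ such that, whenever $\|f\|_2^2\le M$,
\[
\CI(\Theta_*,f)\ge c_1\int wf_x^2-C_1\int wn .
\]
\end{lemma}

\begin{proof}
We have $\int wn_{xx}=O(\int wn)$. Also $\int n_x[\Theta_*,\CH]n_x=\frac1\pi\iint k(x,y)n(x)n(y)$, where
\[
k(x,y)=\int_0^1\lambda(1-\lambda)w''(\lambda x+(1-\lambda)y)\,d\lambda=\frac{w(x)+w(y)}{(x-y)^2}-2\,\frac{\Theta_*(x)-\Theta_*(y)}{(x-y)^3}.
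\]
Use the first formula if $|x-y|\le\jb x/2$ and the second otherwise. This gives $|k|\ls w(x)+w(y)$. So $\CI(\Theta_*,f)=4\int we(f)+O(\int wn)$.

Next we show that
\begin{equation}\label{locGN}
\int w\big(n\,\big||D|n\big|+n^3\big)\ls\int w(f_x^2+n).
\end{equation}
Let $J$ be a unit interval and $L=\|f\|_{H^1(3J)}$. As the mass is bounded, $\|n\|_{L^\infty(3J)}\ls L$. Hence $\|n\|_{L^2(J)}\ls L^{1/2}$ and $\|n\|_{H^1(3J)}\ls L^{3/2}$. Cutting $n$ off near $J$ gives $\||D|n\|_{L^2(J)}\ls L^{3/2}$ for the near part, while the far part contributes $O(1)$ pointwise on $J$. So $\int_J(n||D|n|+n^3)\ls L^2$, and summation proves \eqref{locGN}.

Let $0<\ep<1$. Choose a nonzero $\vartheta\in C_c^\infty((-\ep,\ep))$ with $0\le\vartheta\le1$ and $\int\vartheta^6\ge(1-\ep)\int\vartheta^2$. Put $\vartheta_z=\tau_z\vartheta$ and $w_p=w*\vartheta^p/\|\vartheta\|_2^2$. Then $w_p=(1+O(\ep))w$ for $p=2,4,6$. We have the localization identities
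\begin{gather*}
\int|(\vartheta_zf)'|^2=\int\vartheta_z^2f_x^2-\vartheta_z\vartheta_z''n,\\
\int\vartheta_z^2n\,|D|(\vartheta_z^2n)=\int\vartheta_z^4\,n|D|n+\frac1{2\pi}\iint\frac{(\vartheta_z^2(x)-\vartheta_z^2(y))^2}{(x-y)^2}n(x)n(y)\,dx\,dy .
\end{gather*}
The last kernel is $O_\ep(1)$ and vanishes unless $z$ is within $\ep$ of $x$ or $y$. Hence
\[
\|\vartheta\|_2^{-2}\int w(z)E(\vartheta_zf)\,dz=\int w_2f_x^2+\frac\beta2w_4\,n|D|n+\frac\gamma3w_6n^3\,dx+O_\ep\Big(\int wn\Big).
\]
By \eqref{coer}, the left side is at least $c_0\int w_2f_x^2-C_\ep\int wn$. Together with \eqref{locGN}, this gives
\[
\int we(f)\ge(c_0-C\ep)\int wf_x^2-C_\ep\int wn .
\]
It remains to fix $\ep$ small.
\end{proof}

\begin{proposition}[Morawetz estimate]\label{mor}
Let $v\in C([0,T];H^\infty)$ have mass at most $M$ and solve $iv_t+v_{xx}=(\CN(|v|^2)+U)v$, where $U\in L^2([0,T];H^\infty)$ is real. Then
\[
\|\pl_x|v|^2\|_{L^2_{t,x}}^2\ls\|v_x\|_{L^\infty_tL^2_x}+\|U\|_{L^2_{t,x}}^2 .
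\]
\end{proposition}

\begin{proof}
\textbf{Step 1: The $N$-particle identity.}
Put $f=|v|$, $n=f^2$ and $j=2\Im(\bar vv_x)$. Then
\[
n_t=-j_x,\qquad j_t=-\pl_x(4|v_x|^2-n_{xx})-2n\,\pl_x(\CN(n)+U).
\]
Also $4|v_x|^2=4f_x^2+n\mathsf v^2$ almost everywhere, where $\mathsf v=j/n$ on $\{n>0\}$ and $\mathsf v=0$ elsewhere.

Let $r(x_1,\dots,x_N)$ be the distance to the line $x_1=\dots=x_N$. This function is convex and symmetric, and $|\nabla r|=1$. Define
\[
\Theta_N(x_1)=\int\pl_1r\prod_{i\ge2}n(x_i)\,dx_2\cdots dx_N,\qquad\mathcal M_N(t)=\int\Theta_N\,j\,dx,\qquad\mathbf f=\prod_{i=1}^Nf(x_i).
\]
Then $|\mathcal M_N|\ls_N\|v_x\|_2$. By symmetry, the terms of $\mathcal M_N'$ that contain $\mathsf v$ add up to
\[
\frac1N\int\sum_{i,l}(\pl_i\pl_lr)\,\mathsf v(x_i)\mathsf v(x_l)\,\mathbf f^2\ge0 .
\]
For $N=2$ these terms cancel exactly. Hence
\[
\mathcal M_N'\ge\CI(\Theta_N,f)+2\int(\Theta_Nn)_xU .
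\]

Let $H=\|n\|_\infty$, so that $H^3\ls\|n_x\|_2^2$. We have $\|\Theta_N'\|_\infty\ls_NH$. For $N=2$ this holds because $\sqrt2\,\Theta_2=\sgn*n$. For $N\ge3$ it follows from
\[
0\le\pl_1^2r\le r^{-1}\ls|x_1-x_2|^{-1/2}|x_1-x_3|^{-1/2},\qquad\||x|^{-1/2}*n\|_\infty\ls H^{1/2}.
\]
Thus $\|(\Theta_Nn)_x\|_2\ls_N\|n_x\|_2+H^{3/2}\ls\|n_x\|_2$, and
\begin{equation}\label{MN}
\mathcal M_N'\ge\CI(\Theta_N,f)-C_N\|n_x\|_2\|U\|_2 .
\end{equation}

\textbf{Step 2: Many particles.}
Let $N\ge16$ and $R_N=\int r^{-3}\mathbf f^2$, which is finite. Put $\kappa^2=1-1/N$. For almost every $(x_2,\dots,x_N)$ there are $\lambda>0$ and $c\in\R$ with
\[
r=\kappa\big(\lambda^2+(x_1-c)^2\big)^{1/2},\qquad p:=\pl_1r=\kappa\,\Theta_*\Big(\frac{x_1-c}\lambda\Big),\qquad\pl_1^2r=\frac{\kappa^2-p^2}r=\frac{\kappa^4\lambda^2}{r^3}.
\]
Apply Lemma \ref{one} to $\lambda^{1/2}f(c+\lambda\,\cdot)$ and integrate in the other variables. We obtain
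\begin{equation}\label{many}
\CI(\Theta_N,f)\ge c_1\int(\pl_1^2r)(\pl_1\mathbf f)^2-C_1R_N ,
\end{equation}
where $c_1$ and $C_1$ do not depend on $N$.

By symmetry, $\int p^2r^{-3}\mathbf f^2=R_N/N$. A direct computation gives
\[
\pl_1\Big(\frac{p\,\pl_1^2r}r\Big)=\frac{(\kappa^2-p^2)(\kappa^2-5p^2)}{r^3}\ge\frac{1-2/N-6p^2}{r^3}.
\]
Expand $0\le\int(\pl_1^2r)(\pl_1\mathbf f+\frac N4\frac pr\mathbf f)^2$ and integrate the cross term by parts. The result is the Hardy inequality
\[
\int(\pl_1^2r)(\pl_1\mathbf f)^2\ge\Big(\frac N4\Big(1-\frac8N\Big)-\frac N{16}\Big)R_N\ge\frac N{16}R_N .
\]
Fix $N$ with $c_1N/16\ge C_1+1$. Then \eqref{many} gives $\CI(\Theta_N,f)\ge R_N$.

\textbf{Step 3: Two particles.}
Calder\'on's commutator theorem \cite{Ca} states that $\|[\Theta,\CH]g'\|_2\ls\|\Theta'\|_\infty\|g\|_2$. Using it in \eqref{I} with $\Theta=\sgn*n$, we get
\[
\sqrt2\,\CI(\Theta_2,f)\ge4\|n_x\|_2^2-C(H^{3/2}\|n_x\|_2+H^3)\ge3\|n_x\|_2^2-CH^3 .
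\]
For every $\ep>0$ we have $H^3\le\ep\|n_x\|_2^2+C_\ep R_N$. Indeed, if $H^3>\ep\|n_x\|_2^2$, then $n\ge H/2$ on an interval $J$ of length $\ep/(4H)$. The cube $J^N$ then contributes at least $(\sqrt N|J|)^{-3}(H|J|/2)^N\gtrsim_\ep H^3$ to $R_N$.

Therefore, for a large constant $C'$, \eqref{MN} yields
\[
\frac d{dt}\big(\sqrt2\,\mathcal M_2+C'\mathcal M_N\big)\ge2\|n_x\|_2^2-C\|n_x\|_2\|U\|_2\ge\|n_x\|_2^2-C\|U\|_2^2 .
\]
Integration over $[0,T]$ completes the proof.
\end{proof}

\section{Proof of the well-posedness and scattering results}
\subsection{Local well-posedness}
We use the notion of solution introduced in \cite{H1}.

\begin{definition}\label{def:sol}
Let $I$ be an interval and $t_0\in I$. A function $u\in C(I;L^2)$ is a solution of \eqref{NLS} if $\varrho=|u|^2\in L^2_{\rm loc}(I;H^{1/2})$ and
\[
u(t)=S_V(t,t_0)u(t_0),\qquad V=a(D)\varrho+\mu\varrho^2 .
\]
\end{definition}

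By Lemma \ref{prod}$(ii)$, $V\in\CV$ on compact subintervals. By the group law, the definition does not depend on $t_0$, and solutions on adjacent intervals can be joined. Classical solutions in $C_tH^2_x$ are solutions in this sense, because their potential is bounded.

We first remove $\alpha$ by the gauge transformation $\CG_\lambda f=\exp(i\lambda\int_{-\infty}^x|f|^2)f$, which is standard for smooth solutions \cite{HO,GL}.

\begin{lemma}\label{gauge}
If $u$ solves \eqref{NLS}, then $\CG_\lambda u$ solves \eqref{NLS} with $(\alpha,\mu)$ replaced by $(\alpha-2\lambda,\ \mu+\lambda\alpha-\lambda^2)$.
\end{lemma}

\begin{proof}
Work on a compact interval containing $t_0=0$. Let $V_l=\chi(D/l)V$, $u_l=S_{V_l}\chi(D/l)u(0)$, $\varrho_l=|u_l|^2$ and $e_l=\chi(D/l)\varrho-\varrho_l$. By Section \ref{sec:ext}, $u_l\to u$ in $C_tL^2_x$. Moreover $\varrho_l\to\varrho$ and $e_l\to0$ in $L^2_tH^{1/2}_x\cap L^\infty_tL^1_x$, hence also in $L^3_{t,x}\cap L^4_tL^2_x$. We have $\Im V_l=-\alpha\pl_x(\varrho_l+e_l)$ and
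\[
\pl_t\varrho_l=-2\pl_x\Im(\bar u_l\pl_xu_l)+2\varrho_l\Im V_l .
\]
A direct computation shows that $\CG_\lambda u_l$ solves the linear equation with potential
\[
V_l+2i\lambda\pl_x\varrho_l+(\lambda\alpha-\lambda^2)\varrho_l^2+2\lambda\alpha\int_{-\infty}^x\varrho_l\,\pl_xe_l .
\]
The first three terms converge in $\CV$ to the asserted potential.

Decompose the last integrand by an inhomogeneous Littlewood--Paley decomposition. Consider first the terms in which the frequency of $e_l$ is at most a constant times that of $\varrho_l$. Their sum tends to zero in $L^1_{t,x}$ by Schur's test, so its primitive tends to zero in $L^1_tL^\infty_x$. The primitive of the remaining terms is a Coifman--Meyer paraproduct of $\varrho_l$ and $e_l$. Such operators map $L^3\times L^3$ to $L^{3/2}$ and $L^2\times L^2$ to $L^1$ \cite{CM}, so this part tends to zero in $\mathcal W$. We pass to the limit by Section \ref{sec:ext}, treating the $L^1_tL^\infty_x$ error by Duhamel's formula.
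\end{proof}

The map $\CG_\lambda$ has inverse $\CG_{-\lambda}$, preserves $|f|$, and is Lipschitz on bounded sets of $L^2$. It preserves equicontinuity, since $\|\delta_h\CG_\lambda f\|_2\le\|\delta_hf\|_2+|\lambda|\|f\|_2\sup_x\int_x^{x+|h|}|f|^2$. So until the end of the proof of $(iii)$ we assume that $\alpha=0$ and $\mu=\gamma$. Then $V=\CN(\varrho)+b(D)\varrho$ is real, and the mass is conserved. Since $\ov{u(-t)}$ is also a solution, it suffices to work forward in time.

The rescaled function $u^K(t,x)=K^{-1/2}u(t/K^2,x/K)$ solves the equation with $b$ replaced by $b_K(\xi)=K^{-1}b(K\xi)$. As $K\to\infty$,
\begin{equation}\label{scale}
\sup_\xi\frac{|b_K(\xi)|}{\jb\xi}\to0,\qquad\fh(\phi^K)^2=\int\frac{\xi^2}{K^2+\xi^2}|\widehat\phi|^2\,d\xi\to0 .
\end{equation}
A bounded set is equicontinuous exactly when the second limit is uniform on it.

\begin{proposition}[Local well-posedness]\label{LWP}
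For each $M>0$ there is $\ep_1>0$ such that the following holds if $|b(\xi)|\le\ep_1\jb\xi$. Every $\phi$ with $\|\phi\|_2^2\le M$ and $\fh(\phi)\le\ep_1$ generates a solution on $[0,1]$, and $(u,|u|^2)\in C_tL^2_x\times L^2_tH^{1/2}_x$ is a Lipschitz function of such $\phi$. Moreover, for any $b$ as in \eqref{ass}, two solutions that agree at one time coincide.
\end{proposition}

\begin{proof}
We seek a fixed point of $G(V)=\CN(\varrho)+b(D)\varrho$, where $\varrho=|S_V\phi|^2$, in the real space $\CV_\R([0,1])$. By Section \ref{sec:ext} and Lemma \ref{prod}$(ii)$, $G$ has bounded first and second derivatives on a fixed ball and is Lipschitz in $\phi$. Split $\phi=P\phi+\Pi\phi$. Then \eqref{OT} gives $\||S\phi|^2\|_{\dot Y}\ls\ep_1$, so $\|G(0)\|_\CV\ls\ep_1$.

On $[0,1]$, the operator $\CL=\CL_{0,\phi}$ maps $\CV_\R$ boundedly into $\CZ_\R$ by Proposition \ref{short}. By Proposition \ref{inv}, $1-\beta\CL$ therefore has the bounded inverse $1+(1-\beta\CL)^{-1}\beta\CL$ on $\CV_\R$. With $\sigma=\sigma[U]$,
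\[
G'(0)U-\beta\CL U=\beta|D|P\sigma+b(D)\sigma+2\gamma|S\phi|^2\sigma .
\]
Each term has $\CV$ norm $O(\ep_1^{1/2}\|U\|_\CV)$. For the first, use $\|SP\phi\|_{L^\infty_{t,x}}^2+\|\Pi\phi\|_2\ls\ep_1$ and Bernstein's inequality. For the last, use Lemma \ref{prod}$(ii)$. So the map
\[
V\mapsto(1-\beta\CL)^{-1}\big(G(V)-\beta\CL V\big)
\]
has Lipschitz constant $O(r_0+\ep_1^{1/2})$ on the ball of radius $r_0$, and has size $O(\ep_1)$ at $0$. Choose $r_0$ small and then $\ep_1\ll r_0$. We obtain a unique fixed point in this ball, and it is Lipschitz in $\phi$.

Finally, suppose that two solutions agree at time $0$. Each satisfies
\[
\||u^K|^2\|_{\dot Y([0,1])}\le\||u|^2\|_{L^2([0,K^{-2}];\dot H^{1/2})}\to0 .
\]
By \eqref{scale}, for large $K$ both rescaled potentials are fixed points in the ball above. Hence the solutions agree for a short time. Uniqueness follows by connectedness.
\end{proof}

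\subsection{Global well-posedness}
\begin{proposition}[A priori estimate]\label{apriori}
Let $M<M_*$. There are $\eta_*\in(0,1)$ and $C_*\ge1$, independent of $T$, with the following property. On $[0,T]$ let $u=S_V\phi$, $\varrho=|u|^2$ and $V=\CN(\varrho)+B$, where $B$ is real. Assume that $\|\phi\|_2^2\le M$ and
\[
\|\varrho\|_{\dot Y}\le\eta_*,\qquad\fh(\phi)+\|B\|_\CV\le\ep,\qquad0<\ep\le\eta_* .
\]
Then $\|\varrho\|_{\dot Y}+\sup_t\fh(u(t))\le C_*\ep^{1/16}$.
\end{proposition}

\begin{proof}
By Lemma \ref{prod}$(ii)$, $\|V\|_\CV\ls\eta_*$. So \eqref{cauchy} and Proposition \ref{inv} apply if $\eta_*$ is small.

\textbf{Step 1: Regularity of the potential.}
We claim that for all $h\in\R$,
\begin{equation}\label{reg}
z_h:=\|\delta_hV\|_\CZ\ls|h|+\ep,\qquad\|\Delta_hV\|_\CZ\ls h^2+\ep .
\end{equation}
For $|h|\ge1$ this follows from \eqref{VZ}. Let $|h|\le1$. Then $z_{-h}=z_h\ls\eta_*$ and $\|\delta_h\phi\|_2\ls\ep$. Since $\tau_hu=S_{V+\delta_hV}(\phi+\delta_h\phi)$, \eqref{X} and \eqref{cauchy} give
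\begin{equation}\label{drho}
\|\delta_h\varrho\|_Y\ls z_h+\ep,\qquad\|\delta_h\varrho-\sigma[\delta_hV]\|_Y\ls z_h^2+\ep .
\end{equation}
Write the equation for $V$ as
\begin{equation}\label{Veq}
V=PV+\beta A\varrho+\gamma\Pi(\varrho^2)+\Pi B .
\end{equation}
Apply $\delta_h$. Using $\delta_h(\varrho^2)=(\varrho+\tau_h\varrho)\delta_h\varrho$, \eqref{VZ}, \eqref{drho} and Lemma \ref{prod}$(ii)$, we find
\[
\|(1-\beta\CL_{V,\phi})\delta_hV\|_\CZ\ls|h|+z_h^2+\eta_*^{1/2}z_h+\ep .
\]
Proposition \ref{inv} gives the first bound in \eqref{reg}, after the two middle terms are absorbed.

Next apply $\Delta_h$ to \eqref{Veq}. Adding \eqref{drho} for $h$ and $-h$ gives $\|\Delta_h\varrho-\sigma[\Delta_hV]\|_Y\ls h^2+\ep$. Also $\Delta_h(\varrho^2)=2\varrho\Delta_h\varrho+(\delta_h\varrho)^2+(\delta_{-h}\varrho)^2$. Therefore
\[
\|(1-\beta\CL_{V,\phi})\Delta_hV\|_\CZ\ls h^2+\ep+\eta_*^{1/2}\|\Delta_hV\|_\CZ ,
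\]
and the second bound follows in the same way.

\textbf{Step 2: A smooth approximate solution.}
Let $\tilde V=\chi(\ep^{1/2}D)V$, and let $\varphi$ be the kernel of this multiplier. It is an even Schwartz function of integral one and width $\ep^{1/2}$. We have
\[
\tilde V-V=\frac12\int\varphi(h)\Delta_hV\,dh,\qquad\tilde V_x=\int\varphi'(h)\delta_hV\,dh,\qquad\tilde V_{xx}=\frac12\int\varphi''(h)\Delta_hV\,dh .
\]
So \eqref{reg} gives $\|\tilde V-V\|_\CZ\ls\ep$ and $\|\tilde V_x\|_\CZ+\|\tilde V_{xx}\|_\CZ\ls1$. The function $v=S_{\tilde V}P\phi$ is smooth in $x$ and has mass at most $M$. By \eqref{cauchy} and \eqref{deriv},
\[
\|u-v\|_X\ls\ep,\qquad\|v\|_X+\|v_x\|_X+\|v_{xx}\|_X\ls1 .
\]
Put $n=|v|^2$ and $j=2\Im(\bar vv_x)$. By \eqref{X},
\[
\|\varrho-n\|_Y\ls\ep,\qquad\|n\|_Y+\|n_x\|_Y\ls1,\qquad\|j_x\|_{L^2_{t,x}}\ls\|j\|_{\dot Y}+\|j_x\|_{\dot Y}\ls1 .
\]
The function $v$ solves $iv_t+v_{xx}=(\CN(n)+U)v$ with the real potential
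\[
U=\tilde V-\CN(n)=(\tilde V-V)+B+\CN(\varrho)-\CN(n).
\]
By Lemma \ref{prod}$(ii)$, the second expression gives $\|U\|_\CV\ls\ep$ and the first gives $\|U_x\|_\CV\ls1$. Interpolating between $L^2_tH^{-3/4}_x$ and $L^2_tH^{1/4}_x$, we obtain $\|U\|_{L^2_{t,x}}\ls\ep^{1/4}$.

\textbf{Step 3: Energy and Morawetz estimates.}
We have $\frac d{dt}E(v)=-\int Un_t=\int Uj_x$ and $E(P\phi)\ls\ep^2$. By \eqref{coer}, it follows that $\|v_x\|^2_{L^\infty_tL^2_x}\ls\ep^{1/4}$. Proposition \ref{mor} then gives $\|n_x\|^2_{L^2_{t,x}}\ls\ep^{1/8}$. Finally,
\[
\|\varrho\|_{\dot Y}\le\|n_x\|_{L^2_{t,x}}+C\ep,\qquad\fh(u(t))\le\|v_x(t)\|_2+C\ep .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} $(i)$ and $(ii)$]
Fix $M<M_*$, $T<\infty$, and an equicontinuous set $\Omega$ with masses below $M$. Let $\ep>0$ be any number with $C_*\ep^{1/16}\le\min(\eta_*/2,\ep_1)$. By \eqref{ass} there is $L$ such that $|b(\xi)|\le\frac\ep4|\xi|+L\,1_{|\xi|\le L}$. If $\|\varrho\|_{L^\infty_tL^1_x}\le M$ and $\|\varrho\|_{\dot Y}\le1$ on a subinterval of $[0,K^2T]$, then
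\[
\|b_K(D)\varrho\|_\CV\le\frac\ep4+\frac LK\Big(\frac LK\Big)^{1/2}M(K^2T)^{1/2}\le\frac\ep2
\]
for large $K$. By \eqref{scale}, we can increase $K$ so that $|b_K|\le\ep_1\jb\xi$ and $\Omega$ lies in the open set
\[
\Omega'=\{\phi:\|\phi\|_2^2<M,\ \fh(\phi^K)<\ep/2\}.
\]

Let $\phi\in\Omega'$, and suppose that $u^K$ exists on $[0,T']\subset[0,K^2T]$. The function $t\mapsto\||u^K|^2\|_{\dot Y([0,t])}$ is continuous and vanishes at $0$. By Proposition \ref{apriori}, it is at most $\eta_*/2$ whenever it is at most $\eta_*$. So it is at most $\eta_*/2$ on $[0,T']$, and
\begin{equation}\label{equi}
\sup_{t\le T'}\fh(u^K(t))\le C_*\ep^{1/16}\le\ep_1 .
\end{equation}
Proposition \ref{LWP} therefore continues $u^K$ by one more unit of time. After finitely many steps the solution covers $[0,K^2T]$, and it is a Lipschitz function of $\phi\in\Omega'$. Taking $\Omega$ to be a single point proves $(i)$. Since $\ep$ can be arbitrarily small, \eqref{equi} proves $(ii)$. If $b=0$, then $K$ does not depend on $T$.
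\end{proof}

\subsection{Scattering and sharpness}
\begin{proof}[Proof of Theorem \ref{main} $(iii)$ and $(iv)$]
Let $b=0$, and first let $\alpha=0$. The pseudoconformal transformation
\[
(\mathcal Cu)(t,x)=t^{-1/2}e^{ix^2/(4t)}\,\ov{u(1/t,x/t)},\qquad t>0,
\]
is an involution, and $\|\mathcal Cu(t)\|_2=\|u(1/t)\|_2$. It maps solutions of the linear equation with real potential $V$ to solutions with potential $t^{-2}V(1/t,x/t)$. This is classical for regular $V$. It extends by density, because the change of potential is continuous in $\CV$ on compact subintervals of $(0,\infty)$. By the homogeneity of $\CN$, $\mathcal C$ maps solutions of \eqref{NLS} to solutions.

Let $u$ have mass below $M_*$. By $(i)$ and uniqueness, $\mathcal Cu$ is the restriction of a global solution $\tilde u$. Hence $\|\tilde u(t)-S(t)\tilde u(0)\|_2\to0$ as $t\downarrow0$. Applying $\mathcal C$, which preserves free solutions, we see that $u$ scatters as $t\to+\infty$. By a change of variables, the norms $\|u\|_{L^6_{t,x}}$ and $\||u|^2\|_{L^2\dot H^{1/2}}$ over $[1,\infty)$ equal those of $\tilde u$ over $(0,1]$. These are finite because $\||f|^2\|_3^3\ls\|f\|_2^2\||f|^2\|_{\dot H^{1/2}}^2$. Time reversal covers $t\to-\infty$.

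For general $\alpha$ we have $u=\CG_{-\alpha/2}v$, where $v$ scatters. Recall that $S(t)f=\mathcal D_t\widehat f+o(1)$ in $L^2$ as $|t|\to\infty$, where $\mathcal D_tg=(2it)^{-1/2}e^{ix^2/(4t)}g(x/2t)$. For $t>0$ we have $\CG_\lambda\mathcal D_tg=\mathcal D_t\CG_\lambda g$. For $t<0$ we have $\CG_\lambda\mathcal D_tg=e^{i\lambda\|g\|_2^2}\mathcal D_t\CG_{-\lambda}g$. Since $\CG_\lambda$ is Lipschitz on bounded sets, $u$ scatters too. This proves $(iii)$.

If $M_*<\infty$, take $Q$ and $\lambda$ from Proposition \ref{thr}. Then $e^{i\lambda t}Q$ is a standing wave of the gauged equation. Its image under $\mathcal C$ has density $t^{-1}Q(x/t)^2$, which tends to a Dirac mass as $t\downarrow0$. So this solution cannot be continued to $t=0$. Applying $\CG_{-\alpha/2}$ proves $(iv)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $a_\pm=\beta\pm\alpha$ and $\gamma=\alpha^2/4$. By Proposition \ref{thr}, $M_*=\infty$ if and only if $\beta\ge0$ or $|\alpha|>|\beta|$. For $a\not\equiv0$ this means $\max(a_+,a_-)=\beta+|\alpha|>0$. Now apply Theorem \ref{main}.
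\end{proof}

\appendix
\section{Product estimates}\label{app:A}
\begin{lemma}\label{prod}
The following estimates hold uniformly in the time interval.
\begin{itemize}
\item[$(i)$] $|\iint Z\sigma|\ls\|Z\|_\CZ(\|\sigma\|_{\dot Y}+\|\Pi\sigma\|_{L^3_{t,x}})\ls\|Z\|_\CZ\|\sigma\|_Y$.
\item[$(ii)$] $\|\sigma\nu\|_\CV\ls(\|\sigma\|_{\dot Y}\|\sigma\|_Y\|\nu\|_{\dot Y}\|\nu\|_Y)^{1/2}$.
\item[$(iii)$] $|\iint Z\sigma\,(\sgn*\nu)|+|\iint Z\,(\psi(D)\sigma)(\sgn*\nu)|\ls\|Z\|_\CZ\|\sigma\|_Y\|\nu\|_Y$.
\end{itemize}
\end{lemma}

\begin{proof}
At a fixed time, let $m=\|\sigma\|_1$ and $y=\|\sigma_x\|_{H^{-1/2}}$. The Gagliardo--Nirenberg inequalities give $\|\Pi\sigma\|_3^3\ls my^2$, $\|\Pi\sigma\|_2^2\ls my$ and $\|P\sigma\|_4^2\ls my$. Therefore
\begin{equation}\label{GN}
\|\Pi\sigma\|_{L^3_{t,x}}+\|\Pi\sigma\|_{L^4_tL^2_x}+\|P\sigma\|_{L^4_{t,x}}\ls(\|\sigma\|_{\dot Y}\|\sigma\|_Y)^{1/2}.
\end{equation}
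Part $(i)$ follows from this and the definition of $\CZ$. For $(ii)$, use H\"older's inequality and \eqref{GN}. It places $\Pi\sigma\,\Pi\nu$ in $\mathcal W$, $P\sigma\,P\nu$ in $L^2_{t,x}$, and the mixed terms in $L^2_tL^{4/3}_x\subset L^2_tH^{-1/2}_x$.

For $(iii)$, let $\Theta=\sgn*\nu$, so that $|\Theta|\le\|\nu\|_Y$ and $\Theta_x=2\nu$. Let $g$ be $\sigma$ or $\psi(D)\sigma$. By Plancherel's theorem, $\|f_x\|_{H^{-1/2}}^2\sim\int_{-1}^1\|\delta_hf\|_2^2\,h^{-2}dh$. Write $\delta_h(g\Theta)=\delta_hg\,\tau_h\Theta+g\,\delta_h\Theta$ and apply Hardy's inequality in $h$ to the second term. We get
\[
\|g\Theta\|_{\dot Y}^2\ls\|\nu\|_Y^2\|g\|_{\dot Y}^2+\int\!\!\iint_{|x-y|\le1}|g(t,x)|^2|\nu(t,y)|^2\,dx\,dy\,dt .
\]
The last term is bounded by the squared $L^4_t(L^2_x+L^4_x)$ norms of $g$ and $\nu$. So \eqref{GN} gives $\|g\Theta\|_{\dot Y}\ls\|\sigma\|_Y\|\nu\|_Y$. In addition, $g\Theta$ has this bound in $L^\infty_tL^1_x$ if $g=\sigma$, and in $L^3_{t,x}$ if $g=\psi(D)\sigma=i\CH\Pi\sigma$. In both cases $(i)$ applies.
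\end{proof}

\section{The mass threshold}\label{app:B}
We have
\begin{equation}\label{pot}
\big|E(f)-\|f'\|_2^2\big|\ls\|f\|_\infty^2\|f\|_2\|f'\|_2+\|f\|_\infty^4\|f\|_2^2 .
\end{equation}
Since $\|f\|_\infty^2\le\|f\|_2\|f'\|_2$, this shows that $M_*>0$.

\begin{proposition}\label{thr}
If $M_*<\infty$, there are $\lambda\in\R$ and a real $Q\in H^2$ such that
\[
\|Q\|_2^2=M_*,\qquad E(Q)=0,\qquad-Q''+\CN(Q^2)Q+\lambda Q=0 .
\]
Moreover, $M_*=\infty$ if and only if $\min(\beta,\gamma)\ge0$ or $\gamma>\beta^2/4$. If $\beta<0$ and $\gamma=\beta^2/4$, then $M_*=2\pi/|\beta|$.
\end{proposition}

\begin{proof}
Let $M_*<\infty$. Taking absolute values and rescaling, we find $f_l\ge0$ with $\|f_l'\|_2=1$, $\|f_l\|_2^2\le M_*+1/l$ and $E(f_l)\le1/l$. By \eqref{pot}, $\|f_l\|_\infty\gtrsim1$. After translating and passing to a subsequence, $f_l\rightharpoonup Q\ne0$ in $H^1$. The remainder $r_l=f_l-Q$ tends to zero locally uniformly. Hence $Qr_l\to0$ in $H^{1/2}$ and $r_l^2\rightharpoonup0$ in $H^1$. It follows that
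\[
E(f_l)=E(Q)+E(r_l)+o(1),\qquad\|f_l\|_2^2=\|Q\|_2^2+\|r_l\|_2^2+o(1).
\]
For large $l$ we have $\|r_l\|_2^2<M_*$, so $E(r_l)\ge0$. Thus $E(Q)\le0$, which forces $\|Q\|_2^2=M_*$. By continuity, $E\ge0$ on the sphere of mass $M_*$. So $E(Q)=0$ and $Q$ minimizes $E$ on this sphere. The Euler--Lagrange equation follows, and it implies $Q\in H^2$.

Clearly $M_*=\infty$ if $\beta,\gamma\ge0$. If $\gamma<0$, functions of large amplitude have negative energy, so $M_*<\infty$. Now let $\beta<0$ and $\gamma\ge\beta^2/4$. Put $\theta=\beta^2/(4\gamma)\le1$ and $c=|\beta|/(2\theta)$. For real $f$ and $n=f^2$ we have $\int(n+i\CH n)^3=0$, and so $3\int n(\CH n)^2=\int n^3$. As in \cite{GL}, this lets us complete a square:
\[
E(f)=(1-\theta)\|f'\|_2^2+\theta\,\|f'+cf\,\CH n\|_2^2 .
\]
If $\theta<1$, then $M_*=\infty$. If $\theta=1$, the energy vanishes for $n=2/(|\beta|\jb x^2)$. Conversely, $E(f)=0$ implies $n'=-2c\,n\CH n$. Testing this against $R\arctan(x/R)$ and letting $R\to\infty$ gives $\int n=(c/\pi)(\int n)^2$. So $M_*=\pi/c=2\pi/|\beta|$. Finally, if $\beta<0$ and $\gamma<\beta^2/4$, the same explicit function has negative energy, so $M_*<\infty$.
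\end{proof}

\end{document}
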